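# Soliton resolution for the Schrödinger equation with a point nonlinearity in dimensions one, two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Schrödinger equation in $\mathbb R^d$, $d\le3$, with a power or polynomial nonlinearity concentrated at a point. We prove that every solution bounded in the energy space resolves into a standing wave and a free wave. No smallness, spatial decay, stability or Fermi golden rule assumption is made. This solves a problem of Komech and Komech. The remainder vanishes in the homogeneous energy norm, and in the full energy norm under an explicit condition that always holds for the two-dimensional defocusing model. For general smooth nonlinearities the result is false: we construct breathers.

## 1. Introduction

### The model

For $\lambda\in\mathbb C\setminus(-\infty,0]$ define the following, where $\gamma_E$ is Euler's constant.

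| $d$ | $G_\lambda(x)$ | $m(\lambda)$ |
|---|---|---|
| 1 | $e^{-\sqrt\lambda\lvert x\rvert}$ | $2\sqrt\lambda$ |
| 2 | $K_0(\sqrt\lambda\lvert x\rvert)/2\pi$ | $\frac{\log\lambda}{4\pi}+\frac{\gamma_E-\log2}{2\pi}$ |
| 3 | $e^{-\sqrt\lambda\lvert x\rvert}/4\pi\lvert x\rvert$ | $\sqrt\lambda/4\pi$ |

The energy space $X$, the charge $q$, the form $Q$ and the homogeneous norm are as follows.

* For $d=1$: $X=H^1$, $q(\psi)=\psi(0)$, $Q(\psi)=\|\psi'\|_2^2$ and $\|\psi\|_{\dot X}=|q|+\|\psi'\|_2$.
* For $d=2,3$: $X=\{\psi=\phi+qG_1:\phi\in H^1,\ q\in\mathbb C\}$, $Q(\psi)=\|\phi\|_{H^1}^2-\|\psi\|_2^2+m(1)|q|^2$ and $\|\psi\|_{\dot X}=|q|+\|\nabla\phi\|_2$.

The norm of $X$ is $\|\cdot\|_{\dot X}+\|\cdot\|_2$. For real $c$, the form $Q-c|q|^2$ is closed and bounded below on $X$. It defines the point interaction Hamiltonian $H_c$, whose resolvent differs from that of $-\Delta$ by an operator of rank at most one [1, 2]. Inner products are antilinear in the first argument. Direct computation gives $q(G_\lambda)=1$ and
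$$Q(\chi,G_\lambda)+\lambda\langle\chi,G_\lambda\rangle=m(\lambda)\overline{q(\chi)}\quad(\chi\in X),\qquad \|G_\lambda\|_2^2=m'(\lambda)\quad(\lambda>0).\tag{1.1}$$

Let $a:[0,\infty)\to\mathbb R$ be continuous, with $F(z)=a(|z|^2)z$ locally Lipschitz. A *solution* is a continuous $X$-valued function such that
$$i\frac d{dt}\langle\chi,\psi\rangle=Q(\chi,\psi)-\overline{q(\chi)}\,F(q(\psi))\qquad\text{for all }\chi\in X.\tag{1.2}$$
For $d=1$ this is $i\psi_t=-\psi_{xx}-\delta(x)F(\psi(t,0))$. For $d=2$ it is the time-dependent point interaction of Carlone, Correggi and Figari [3], with self-consistent coupling $\alpha(t)=-a(|q(t)|^2)$.

The energy is $E(\psi)=Q(\psi)-\int_0^{|q|^2}a$. The standing waves are $e^{i\omega t}zG_\omega$, with profiles in
$$\mathcal S=\{0\}\cup\{zG_\omega:\ z\ne0,\ \omega>0,\ m(\omega)=a(|z|^2)\}.$$

### Previous work

The Cauchy problem was solved by Adami and Teta for $d=1$ [4], and by Adami, Dell'Antonio, Figari and Teta for $d=3$ [5]. For $d=2$, Carlone, Correggi and Tentarelli [6] treated $a=\beta s^\sigma$ with $\sigma\ge1/2$ and data in a proper subspace of $X$. See [2] for a survey.

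The long-time results known to me are of two kinds.

* **Near a standing wave.** Asymptotic stability under spectral hypotheses, for small localized perturbations, is due to Buslaev, Komech, Kopylova and Stuart for $d=1$ [7, 8], and to Adami, Noja and Ortoleva for $d=3$ [9]. For $d=2$, orbital stability is studied in [10].
* **When no standing wave can form.** For $d=1$, scattering is proved by Adami, Fukuizumi and Holmer below the ground state [11], and by Harrop-Griffiths, Killip and Vişan for the defocusing cubic equation [12].

For the Klein–Gordon equation with a polynomial point nonlinearity, Komech and Komech [13] proved that all solutions converge locally to the set of standing waves. There the limit trajectories have compact time spectrum, and Titchmarsh's convolution theorem applies. For the Schrödinger equation the spectrum is confined only to a half-line, and that proof breaks down. The Schrödinger case is posed as an open problem in [14] and again in [15]. Convergence to a single frequency and non-polynomial nonlinearities are also listed as open in [14].

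### Results

**Proposition 1.** *Every $\psi_0\in X$ generates a unique maximal solution, which conserves $\|\psi\|_2$ and $E$. If its charge is bounded for positive times, it exists and is bounded in $X$ on $[0,\infty)$. This holds for all data if $a$ is bounded above, or if $d\in\{1,3\}$ and $a(s)\le C(1+s^\sigma)$ with $\sigma<1$.*

For $d=2$ this removes both restrictions of [6].

Call $a$ **admissible** if it is a nonconstant real polynomial, or if $a(s)=\alpha+\beta s^\sigma$ with $\alpha,\beta\in\mathbb R$, $\beta\ne0$ and $\sigma>0$.

**Theorem A (resolution).** *Let $d\in\{1,2,3\}$, let $a$ be admissible, and let $\psi$ be a solution on $[0,\infty)$ with bounded charge. There is $\phi_+\in H^1(\mathbb R^d)$ with the following properties.*

*(i) Every sequence $t_n\to\infty$ has a subsequence along which $\|\psi(t_n)-u-e^{it_n\Delta}\phi_+\|_{\dot X}\to0$ for some $u\in\mathcal S$. Moreover $E(\psi_0)=E(u)+\|\nabla\phi_+\|_2^2$.*

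*(ii) Exclude the mass-critical case $d\in\{1,3\}$, $a(s)=\beta s$, $\beta>0$. Then there are a single $u\in\mathcal S$ and a real function $\theta$ such that*
$$\psi(t)=e^{i\theta(t)}u+e^{it\Delta}\phi_++w(t),\qquad \|w(t)\|_{\dot X}\to0.\tag{1.3}$$
*If $u\neq0$ has frequency $\omega$, then $\theta(t+\tau)-\theta(t)\to\omega\tau$ for every $\tau$.*

For $d=1$, part (i) implies convergence to $\mathcal S$ in $H^1_{\rm loc}$, which is the statement asked for in [14, 15]. Part (ii) shows that orbitally stable standing waves are asymptotically stable in the sense of (1.3), whatever their internal modes.

**Theorem B (full energy norm).** *In Theorem A(ii), put $r=|q(u)|$, $c=a(r^2)$ and $\mu=r^2a'(r^2)$, with $\mu=0$ if $r=0$. Then $\|w(t)\|_X\to0$ in each of these cases:*

* *$d=2$ and $4\pi\mu\notin[\log2,1]$;*
* *$d\in\{1,3\}$, $r>0$ and $\mu/c\notin[1/\sqrt2,1]$;*
* *$d\in\{1,3\}$, $r=0$ and $c\ne0$.*

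*In particular, if $d=2$ and $a=\alpha+\beta s^\sigma$ with $\beta<0$, then every $\psi_0\in X$ generates a global solution, and (1.3) holds in the norm of $X$.*

**Theorem C (breathers).** *For each $d\in\{1,2,3\}$ there is a bounded, strictly increasing $a\in C^\infty([0,\infty))$ for which (1.2) has a time-periodic solution with $|q(t)|$ nonconstant. The conclusion of Theorem A(i) fails for this solution.*

I do not prove convergence of the frequency in the mass-critical case, or $L^2$ decay of $w$ outside the cases of Theorem B.

The use of limit trajectories and their spectra in Section 3 follows [13]. The new ingredient is the rigidity theorem of Section 4. A limit charge is holomorphic for $\operatorname{Im}t>0$ and satisfies $m(-i\partial_t)q=F(q)$. Since $F(q)/q$ is real on the real axis, $q$ can be continued to the lower half-plane. There the local operation $F$ and the nonlocal operation $m(-i\partial_t)$ act on singularities in incompatible ways.

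We write $\hat g(\lambda)=\int e^{-i\lambda t}g(t)\,dt$, $\operatorname{spec}g=\operatorname{supp}\hat g$, $D=-i\partial_t$, $q(t)=q(\psi(t))$ and $f(t)=F(q(t))$.

## 2. Spectral representation and the Cauchy problem

On the orthogonal complement of the radial functions (even functions if $d=1$), we have $q=0$ and (1.2) is the free equation. So we assume from now on that $\psi$ is radial.

The $G_\lambda$ span a dense subspace of $L^2_{\rm rad}$. By (1.1) and the spectral theorem, we may identify $L^2_{\rm rad}$ with a space $L^2(\nu_c)$ in which $H_c$ is multiplication by $\xi$ and
$$q(\psi)=\int\psi\,d\nu_c,\qquad G_\lambda(\xi)=\frac{m(\lambda)-c}{\xi+\lambda},\qquad\int\frac{d\nu_c(\xi)}{\xi+\lambda}=\frac1{m(\lambda)-c}.$$
The radial part of $X$ becomes $L^2((1+|\xi|)\nu_c)$.

By Stieltjes inversion, $\nu_c$ has the smooth positive density $n_c(\xi)=\pi^{-1}\operatorname{Im}\,(m(-\xi-i0)-c)^{-1}$ on $(0,\infty)$. Its only other part is an atom of mass $1/m'(\omega)$ at $-\omega$, present when $c=m(\omega)$ for some $\omega>0$. As $\xi\to\infty$,
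$$n_c(\xi)\asymp\xi^{-1/2}\quad(d=1,3),\qquad n_c(\xi)\asymp(\log\xi)^{-2}\quad(d=2).\tag{2.1}$$
The density is bounded unless $d\in\{1,3\}$ and $c=0$.

Until Section 6 we take $c=0$ and drop the index. Equation (1.2) becomes
$$\psi(t,\xi)=e^{-i\xi t}\Big(\psi_0(\xi)+i\int_0^te^{i\xi s}f(s)\,ds\Big).\tag{2.2}$$
When $\lambda>0$ and $m(\lambda)>0$, Cauchy–Schwarz gives
$$|q(\psi)|^2\le\big(Q(\psi)+\lambda\|\psi\|_2^2\big)/m(\lambda).\tag{2.3}$$

**Lemma 2.** *Two solutions of (2.2) that are bounded in $X$ on $[0,T]$, $T\le1$, satisfy*
$$\|q_1-q_2\|_{L^2(0,T)}\le C\|\psi_1(0)-\psi_2(0)\|_2,$$
*where $C$ depends only on $F$ and on a bound for $|q_1|,|q_2|$.*

*Proof.* Subtract the two equations and integrate over $\xi\le N$ with respect to $\nu$. By Cauchy–Schwarz on $\xi\le1$ and Plancherel on $\xi>1$, the initial data contribute at most $C\|\psi_1(0)-\psi_2(0)\|_2$ in $L^2(0,T)$.

The other term is a causal convolution applied to $f_1-f_2$, with symbol $\int_{\xi\le N}(\xi+\lambda)^{-1}d\nu$. By (2.1) and rearrangement, its norm on $L^2(e^{-2\gamma t}dt)$ is at most
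$$\sup_{\operatorname{Im}\lambda=-\gamma}\int\frac{d\nu}{|\xi+\lambda|}\le\frac C\gamma+C\int_0^\infty\frac{d\xi}{(\xi+\gamma)\log^2(2+\xi)}.$$
This tends to zero as $\gamma\to\infty$. Let $N\to\infty$ using Fatou's lemma. Since $|f_1-f_2|\le C|q_1-q_2|$, the convolution term is absorbed for large $\gamma$. ∎

*Proof of Proposition 1.* First replace $a(s)$ by $a(\min(s,R))$. Restricting $\nu$ to $\xi\le N$ gives a globally Lipschitz ODE that conserves mass and energy. By (2.3), its solutions are bounded in $X$ and Lipschitz in $X^*$, uniformly in $N$.

A subsequence converges weakly in $X$ at every time. The charges then converge pointwise, so the limit solves (2.2). The limit lies in $L^\infty X\cap W^{1,\infty}X^*$, so its mass can be differentiated and is conserved. Weak lower semicontinuity gives $E(\psi(t))\le E(\psi_0)$. Lemma 2 gives uniqueness, and time reversal then gives equality of the energies. Weak continuity and the conservation laws imply continuity in $X$.

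This function solves the original equation as long as $|q|^2<R$, which gives local existence and the continuation criterion. A bound on $q$ bounds the $X$ norm, by conservation of energy. The last assertion follows from the conservation laws and (2.3), which for $d=1,3$ yields $|q|^2\le C\|\psi\|_2Q(\psi)^{1/2}$. ∎

Now let $\psi$ be as in Theorem A. It is bounded in $X$ and Lipschitz in $X^*$, so $\|\psi(t+h)-\psi(t)\|_2^2\le Ch$. By (2.3) with $\lambda$ large, $q$ is uniformly continuous on $[0,\infty)$. Extend $q$ and $f$ by zero to $t<0$. Lemma 2, applied to $\psi$ and $\psi(\cdot+h)$, gives
$$\sup_{t\in\mathbb R}\int_t^{t+1}|f(s+h)-f(s)|^2ds\le Ch\qquad(0<h\le1).\tag{2.4}$$

## 3. Limit charges

By (2.2), $e^{i\xi t}\psi(t,\xi)$ converges in $\mathcal D'(0,\infty)$ as $t\to\infty$. Since $\psi$ is bounded in $X$, the limit satisfies
$$\psi_+(\xi):=\psi_0(\xi)+i\hat f(-\xi)\in L^2\big((0,\infty),(1+\xi)n\,d\xi\big).\tag{3.1}$$
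We set $\psi_+=0$ on the atom, if there is one.

By Arzelà–Ascoli, every sequence $t_n\to\infty$ has a subsequence along which $q(t_n+\cdot)\to q_\infty$ locally uniformly on $\mathbb R$. Put $f_\infty=F(q_\infty)$.

**Lemma 3.** *Every such limit satisfies:*

*(a) $\operatorname{spec}q_\infty$ and $\operatorname{spec}f_\infty$ lie in $[0,\infty)$;*

*(b) $\hat f_\infty=m\,\hat q_\infty$ on $(0,\infty)$;*

*(c) $\displaystyle\limsup_{L\to\infty}\Big|\frac1L\int_0^L(f_\infty-m(\lambda)q_\infty)\,dt\Big|\le C\lambda\sqrt{m'(\lambda)}$ for all $\lambda>0$.*

*Proof.* Put $h_\lambda(t)=\langle G_{\bar\lambda},\psi(t)\rangle$. By (1.1) and (1.2),
$$ih_\lambda'+\lambda h_\lambda=m(\lambda)q-f.\tag{3.2}$$
For $\lambda>0$ we have $|h_\lambda|\le\sqrt{m'(\lambda)}\,\|\psi_0\|_2$. Integrating (3.2) over $[t_n,t_n+L]$ gives (c).

For $\operatorname{Im}\lambda<0$, multiply (3.2) by $e^{-i\lambda t}$ and integrate over $t>0$:
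$$\hat f(\lambda)-m(\lambda)\hat q(\lambda)=ih_\lambda(0)=im(\lambda)\int\frac{\psi_0\,d\nu}{\xi+\lambda}.$$
The function $h_\lambda(0)$ is holomorphic near $(0,\infty)$. Near $(-\infty,0)$ the integral is a Cauchy integral of a locally square integrable density. Letting $\operatorname{Im}\lambda\uparrow0$, we get
$$\hat f-m(\cdot-i0)\hat q\in L^2_{\rm loc}(\mathbb R\setminus\{0\}).$$
By (3.1), $\hat f\in L^2_{\rm loc}(-\infty,0)$. The same then holds for $\hat q$, since $m(\cdot-i0)$ does not vanish there.

Translation by $t_n$ multiplies Fourier transforms by $e^{i\lambda t_n}$. The Riemann–Lebesgue lemma now gives (a) and (b). ∎

## 4. Rigidity

**Theorem 4.** *Let $a$ be admissible. Let $q:\mathbb R\to\mathbb C$ be bounded and continuous, and suppose that $q$ and $f=F(q)$ satisfy (a), (b), (c). Then $q=0$, or $q(t)=ze^{i\omega t}$ with $\omega>0$ and $m(\omega)=a(|z|^2)$.*

Assume $q\not\equiv0$. By (a), $q$ and $f$ extend to bounded holomorphic functions on the upper half-plane $\mathbb C_+$, continuous up to $\mathbb R$. Write $g^*(z)=\overline{g(\bar z)}$ and put
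$$V=f/q.$$
This is meromorphic in $\mathbb C_+$, with real boundary values $a(|q|^2)$ where $q\neq0$. We show that $V$ is entire, and then that it is constant.

### 4.1 The equation in complex time

Define $\ell$ by $\int_0^\infty e^{-\lambda s}\ell(s)\,ds=m(\lambda)/\lambda$. For $d=1,3$, $\ell(s)$ is a positive multiple of $s^{-1/2}$. For $d=2$, $\ell(s)=m(1)-(\log s+\gamma_E)/4\pi$, which is essentially the kernel $\mathcal J$ of [3]. In all cases $\ell$ is holomorphic for $\operatorname{Re}s>0$.

A *ray* will mean a set $z+[0,\infty)\zeta$ with $|\zeta|=1$ and $\operatorname{Im}\zeta>0$. We claim that for $z\in\mathbb C_+$,
$$f'(z)=-\int_z^{z+\infty\zeta}\ell\big(-i(w-z)\big)\,q''(w)\,dw.\tag{4.1}$$
Cauchy's estimate gives $q''(w)=O((\operatorname{Im}w)^{-2})$. So the integral converges absolutely and does not depend on $\zeta$.

Take $\zeta=i$. On the line $\operatorname{Im}z=y>0$, both sides are bounded and have spectrum in $[0,\infty)$. By (b), both have Fourier transform $i\lambda m(\lambda)e^{-\lambda y}\hat q$ on $(0,\infty)$. Their difference is therefore constant on the line, hence on $\mathbb C_+$. It tends to zero as $y\to\infty$, which proves (4.1).

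Suppose now that $q$ continues analytically along a ray starting anywhere in $\mathbb C$. Then it is holomorphic on an $\varepsilon$-neighbourhood of the ray, which is a convex set. The right side of (4.1) is holomorphic there too. Hence *$f$ continues along the same ray, and (4.1) remains true.*

### 4.2 Polynomial nonlinearities: $V$ is entire

**Step 1: $q$ is holomorphic in a strip around $\mathbb R$.** For large $R$, let $h_R$ be the even function equal to $1/m$ on $[R,\infty)$ and, on $[0,R]$, to the tangent line of $1/m$ at $R$. It is convex on $[0,\infty)$ and decreases to zero. By Pólya's criterion it is the Fourier transform of a nonnegative function of integral $h_R(0)$, and $h_R(0)\to0$ as $R\to\infty$.

Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ near $[-1,1]$, and put $\hat K_R=(1-\chi(\cdot/R))h_R$. Then $\|K_R\|_1\to0$. By (a) and (b),
$$q=q_R+K_R*F(q),\qquad q_R=\chi(D/R)q.$$
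The function $q_R$ is entire. On the strip $|\operatorname{Im}z|<1/R$ it is bounded by $C_0\|q\|_\infty$, with $C_0\ge1$ independent of $R$.

For large $R$, the map $g\mapsto q_R+K_R*(a(gg^*)g)$ is a contraction of the ball of radius $2C_0\|q\|_\infty$. This holds both in $L^\infty(\mathbb R)$ and in the space of bounded holomorphic functions on the strip. The two fixed points agree on $\mathbb R$, which proves the claim.

Thus $V=a(qq^*)$ in the strip. By reflection, $V$ is meromorphic on $\mathbb C$, with $V=V^*$ and no real poles.

**Step 2: there are no poles.** Otherwise $V$ has a pole $z_0\in\mathbb C_-$, of order $k\ge1$. Consider the points of $\overline{\mathbb C_-}$ where $q^*=0$, or $V=\infty$, or $V$ is a critical value of the polynomial $a$. They form a locally finite set. Choose a ray $z_0+[0,\infty)\zeta$ that meets this set only at $z_0$.

The root $S=qq^*$ of the equation $a(S)=V$ continues from the real axis down the ray, up to but excluding $z_0$. So do $q=S/q^*$ and $f=Vq$. Near $z_0$, $S$ is a convergent Puiseux series with leading exponent $-k/\deg a$. Hence $q$ and $f$ are convergent Puiseux series with leading exponents $-p$ and $-p-k$, for some $p>0$. In particular,
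$$|f'(z_0+\varepsilon\zeta)|\asymp\varepsilon^{-p-k-1}\qquad(\varepsilon\downarrow0).$$
But $|\ell(s)|\le C|s|^{-1/2}$ for $|s|\le1$, so (4.1) gives
$$|f'(z_0+\varepsilon\zeta)|\le C+C\int_0^1s^{-1/2}(\varepsilon+s)^{-p-2}ds\le C\varepsilon^{-p-3/2}.$$
This contradicts $k\ge1$. Thus $V$ is entire.

### 4.3 Power nonlinearities: $V$ is entire

Here $F$ need not be smooth at zero, so Step 1 above is unavailable. We use monodromy instead.

**Lemma 5.** *Suppose $q$ continues along two distinct rays $R_1,R_2$ from a point $z_*\in\mathbb C_-$. Let $(q_j,f_j)$ be the continuation of $(q,f)$ along $R_j$. If $(q_2,f_2)=\varkappa(q_1,f_1)$ near $z_*$ for a constant $\varkappa$, then $q$ extends holomorphically to the union of $\mathbb C_+$ and the open sector between the rays.*

*Proof.* Let $z=z_*-i\varepsilon$ with $\varepsilon>0$ small. In (4.1) for $f_j'(z)$, deform the path to the segment $[z,z_*]$ followed by $R_j$. In $f_2'-\varkappa f_1'=0$ the integrals over the segment cancel.

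Let $\Gamma$ be the positively oriented boundary of the sector. Put $g=q_2''$ on $R_2$ and $g=\varkappa q_1''$ on $R_1$, so that $g$ is bounded and $O(|w|^{-2})$ at infinity. We have shown that
$$\int_\Gamma\ell\big(-i(w-z)\big)g(w)\,dw=0.$$
By analyticity this holds whenever $\operatorname{Im}z<\operatorname{Im}z_*$.

Differentiate in $z$. For $d=2$ this gives
$$\int_\Gamma\frac{g(w)}{w-z}\,dw=0.\tag{4.2}$$
For $d=1,3$ it gives the same identity with kernel $(-i(w-z))^{-3/2}$. In that case replace $z$ by $z-i\tau$ and integrate against $\tau^{-1/2}d\tau$ over $(0,\infty)$. The double integral converges absolutely, and
$$\int_0^\infty\tau^{-1/2}(s+\tau)^{-3/2}d\tau=2/s\qquad(\operatorname{Re}s>0).$$
So (4.2) holds in every dimension.

The Cauchy integral of $g$ therefore vanishes throughout the exterior of the sector. By the Plemelj formula, its boundary values from the inside equal $g$ away from the vertex. On $R_2\cap\mathbb C_+$ they equal $q''$, so the Cauchy integral equals $q''$ on the part of the sector in $\mathbb C_+$. This extends $q''$ to the stated domain, which is simply connected. Integrating twice extends $q$. ∎

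Let $a=\alpha+\beta s^\sigma$ and $P=(V-\alpha)/\beta$. The real zero set $Z$ of $q$ is closed. It has measure zero because $q$ is a nonzero bounded holomorphic function. On $\mathbb R\setminus Z$ we have $P=|q|^{2\sigma}>0$, so $P$ extends by reflection to a meromorphic function on $\mathbb C\setminus Z$.

Just below a point of $\mathbb R\setminus Z$, the function $P^{1/\sigma}/q^*$ (principal branch) is holomorphic and has boundary values $|q|^2/\bar q=q$. By Morera's theorem it continues $q$ across the axis.

Let $\Sigma\subset\mathbb C_-$ be the countable set consisting of the zeros and poles of $P$ and the zeros of $q^*$. Fix $z_*\in\mathbb C_-\setminus\Sigma$. Almost every ray from $z_*$ avoids $Z\cup\Sigma$. Along such a ray, $q$ and $f$ continue as
$$q=P^{1/\sigma}/q^*,\qquad f=(\alpha+\beta P)q.$$
Any two branches of $P^{1/\sigma}$ at $z_*$ differ by a constant factor. So Lemma 5 applies to any two such rays.

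Letting the angle between the rays increase to $\pi$, we extend $q$ to $\operatorname{Im}z>\operatorname{Im}z_*$. Since $z_*$ can be taken arbitrarily low, $q$ is entire. By Section 4.1 so is $f$, and thus $P$ is meromorphic on $\mathbb C$.

The identity $P'/P=\sigma(qq^*)'/(qq^*)$ holds on $\mathbb R\setminus Z$, hence everywhere. The right side has no negative residues, so $P$ has no poles. Thus $V$ is entire.

### 4.4 End of the proof of Theorem 4

In both cases $V=V^*$ is entire and bounded on $\mathbb R$, and $q,f$ are holomorphic across $\mathbb R$. We show that $V$ is constant. We may assume $f\not\equiv0$.

Use the canonical factorization of bounded holomorphic functions [16, Ch. II]. Holomorphy across $\mathbb R$ excludes singular measures on $\mathbb R$. Hence
$$q=e^{i\tau_qz}B_qO_q,\qquad f=e^{i\tau_fz}B_fO_f,$$
with Blaschke products $B_q,B_f$ and outer functions $O_q,O_f$. Here $\tau_g\ge0$ is the largest $\tau$ for which $e^{-i\tau z}g$ is bounded in $\mathbb C_+$. Since $V$ has no poles, $B_q$ divides $B_f$. Since $|f|\le C|q|$ on $\mathbb R$, we have $|O_f|\le C|O_q|$ in $\mathbb C_+$.

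We claim that $\tau_f\ge\tau_q$. Suppose $\tau_q>0$ and write $y=\operatorname{Im}z$. For $y\ge1$, Cauchy's estimate and (4.1) give $f'=O(e^{-\tau_qy})$. Hence $f=c_0+O(e^{-\tau_qy})$ for a constant $c_0$. Shifting the contour upwards shows that the means of $q$ and $f$ over $[0,L]$ tend to $0$ and $c_0$. Letting $\lambda\downarrow0$ in (c) gives $c_0=0$, which proves the claim.

So $V$ is bounded in $\mathbb C_+$, and by symmetry in $\mathbb C$. By Liouville's theorem it is a constant $v$.

Now $a(|q|^2)=v$ on $\mathbb R$, so $|q|$ is constant. By (b), $(m-v)\hat q=0$ on $(0,\infty)$. As $m$ is strictly increasing and $q$ is bounded, $q=z_0+ze^{i\omega t}$, where the second term can occur only if $m(\omega)=v$ with $\omega>0$. Constancy of $|q|$ forces $z_0z=0$.

Finally, if $q=z_0\ne0$, then (c) gives $|v-m(\lambda)|\le C\lambda\sqrt{m'(\lambda)}$. The right side is $O(\lambda^{3/4})$ for $d=1,3$ and $O(\lambda^{1/2})$ for $d=2$, so this fails as $\lambda\downarrow0$. ∎

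## 5. Proof of Theorem A

Put $v(t)=\psi(t)-e^{-itH}\psi_+$ and $f_t=f(t+\cdot)$. By (2.2) and (3.1),
$$v(t,\xi)=-i\,\widehat{1_{(0,\infty)}f_t}(-\xi)\qquad\text{in }\mathcal D'(0,\infty).\tag{5.1}$$

**Step 1: the weak limit.** Let $t_n\to\infty$. By Lemma 3 and Theorem 4, along a subsequence $q(t_n+\tau)\to ze^{i\omega\tau}$ locally uniformly, where $u=zG_\omega\in\mathcal S$ and possibly $z=0$. We may also assume that $v(t_n)\rightharpoonup v_\infty$ in $X$.

Passing to the limit in (5.1) gives $v_\infty(\xi)=zm(\omega)/(\xi+\omega)=u(\xi)$ for $\xi>0$. Since $e^{-itH}\psi_+\rightharpoonup0$ in $X$, we also have $q(v_\infty)=z=q(u)$. So $v_\infty-u$ is supported on the atom and has integral zero. Hence $v_\infty=u$.

**Step 2: compactness away from frequency zero.** Fix $0<\delta<1$. Let $Y\subset L^2(\mathbb R)$ be the space with norm $\|g\|_Y^2=\int W|\hat g|^2d\lambda$, where
$$W(\lambda)=(2+|\lambda|)^{1/2}\quad(d=1,3),\qquad W(\lambda)=\frac{2+|\lambda|}{\log^2(2+|\lambda|)}\quad(d=2).$$
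Then $W(\xi)\asymp\xi n(\xi)$ for $\xi\ge\delta/2$. By (3.1) we can write $f=f^1+f^2$, with $f^1\in Y$ and $\operatorname{spec}f^2\subset[-\delta/2,\infty)$.

Choose $\Theta$ with $\Theta'$ Schwartz, $\operatorname{spec}\Theta\subset[-\delta/2,\delta/2]$, $\Theta(-\infty)=0$ and $\Theta(+\infty)=1$. Put $\chi=1_{(0,\infty)}-\Theta$. Since $\operatorname{spec}(\Theta f^2_t)\subset[-\delta,\infty)$, (5.1) gives
$$iv(t,\xi)=\widehat{\Theta f_t^1}(-\xi)+\widehat{\chi f_t}(-\xi)\qquad(\xi>\delta).\tag{5.2}$$

Consider the first term. Multiplication by $\Theta(\cdot-t)$ is bounded on $Y$ uniformly in $t$, as one sees by decomposing into unit frequency intervals. It tends strongly to zero on band-limited functions, by dominated convergence, and these are dense in $Y$. Hence $\|\Theta f^1_t\|_Y\to0$.

In the second term, $\chi$ decays rapidly and is smooth apart from one jump. So (2.4) shows that $g_t=\chi f_t$ satisfies $\|g_t(\cdot+h)-g_t\|_2^2\le Ch$, uniformly in $t$. Taking $h=2^{-j}$ gives
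$$\int_{2^j\le|\lambda|\le2^{j+1}}W|\hat g_t|^2d\lambda\le C2^{-j}W(2^j).$$
The right side is summable over $j\ge0$ in every dimension. Since $g_{t_n}$ converges in $L^2$, it converges in $Y$.

By (5.2) and Step 1, $\int_\delta^\infty\xi|v(t_n)-u|^2d\nu\to0$. The integral over $(0,\delta)$ is $O(\delta)$ by the mass bound, and the component on the atom converges by Step 1. Therefore
$$\int|\xi|\,|v(t_n)-u|^2d\nu\to0,\qquad q(v(t_n)-u)\to0.\tag{5.3}$$
For $d=2,3$ we have $Q(\phi+qG_1)=\|\nabla\phi\|_2^2+O(|q|)$ on bounded subsets of $X$. So in all dimensions (5.3) gives $\|v(t_n)-u\|_{\dot X}\to0$. Together with $e^{-itH}\psi_+\rightharpoonup0$ and conservation of energy, it also gives
$$E(\psi_0)=E(u)+Q(\psi_+).\tag{5.4}$$

**Step 3: the free wave.** By the Kuroda–Birman theorem [17, Theorem XI.9], wave operators exist and are complete when the resolvent difference is trace class. So there is $\phi_+$ with $e^{itH}e^{it\Delta}\phi_+\to\psi_+$ in $L^2$. By intertwining, $\phi_+\in H^1$, $\|\phi_+\|_2=\|\psi_+\|_2$ and $\|\nabla\phi_+\|_2^2=Q(\psi_+)$.

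Since $Q=\|\nabla\cdot\|_2^2$ on $H^1$, the vectors $e^{itH}e^{it\Delta}\phi_+$ have the same form norm as their limit. The convergence therefore holds in $X$. Thus $\|e^{-itH}\psi_+-e^{it\Delta}\phi_+\|_X\to0$, and (i) follows.

**Step 4: a single standing wave.** The limit points of $|q(t)|^2$ form a compact interval $J$. For $s\in J\setminus\{0\}$, the corresponding profile has $m(\omega)=a(s)$. By (1.1) its energy is
$$\mathcal E(s)=s\big(m(\omega)-\omega m'(\omega)\big)-\int_0^sa.$$
By (5.4), $\mathcal E$ is constant on $J\setminus\{0\}$. Suppose $J$ has nonempty interior. There,
$$\mathcal E'(s)=sa'(s)-\frac1{4\pi}\quad(d=2),\qquad\mathcal E'(s)=\frac{sa'(s)-a(s)}2\quad(d=1,3).$$
For admissible $a$, the first expression cannot vanish on an interval. The second does so only if $a=\beta s$, and then $m(\omega)=a(s)$ forces $\beta>0$. This is the excluded case.

Hence $|q(t)|$ has a limit $r$. If $r=0$, take $u=0$. Otherwise take $u=rG_\omega$ with $m(\omega)=a(r^2)$, and let $\theta$ be a continuous argument of $q(t)$ for large $t$. Steps 1–3 apply to every sequence $t_n\to\infty$ and give (ii). ∎

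## 6. Proof of Theorem B

By Theorem A it suffices to prove $\|w(t)\|_2\to0$. We show that the charge differs from that of a modulated standing wave by a function in $L^2(dt)$.

Use the spectral representation of $H_c$ with $c=a(r^2)$. Under our hypotheses $n_c$ is bounded. With $g(z)=F(z)-cz$, which is $C^1$ in the real sense, the equation is $i\partial_t\psi=\xi\psi-g(q)$. Assume for now that $c=m(\omega)$ for some $\omega>0$, and put $\kappa=1/m'(\omega)$.

**Step 1: the linearized symbol.** The function
$$k(\lambda)=\int_0^\infty\frac{n_c\,d\xi}{\xi+\lambda}=\frac1{m(\lambda)-c}-\frac\kappa{\lambda-\omega}$$
is bounded and holomorphic on $\mathbb C\setminus(-\infty,0]$. It extends continuously to the closed lower half-plane and vanishes at infinity. Using these boundary values, set
$$\Lambda(\lambda)=1-\mu\big(k(\omega+\lambda)+\overline{k(\omega-\lambda)}\big),\qquad\lambda\in\mathbb R.$$

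We claim that $\inf|\Lambda|>0$. For $|\lambda|>\omega$, exactly one term in the bracket is nonreal. For $|\lambda|\le\omega$, the integral formula shows that the bracket increases with $|\lambda|$ from $2k(\omega)$ to $k(2\omega)+k(0)$. This range is $[4\pi,4\pi/\log2]$ for $d=2$ and $[1/c,\sqrt2/c]$ for $d=1,3$. By hypothesis, either $\mu=0$ or $1/\mu$ lies outside it. Since $\Lambda\to1$ at infinity, the claim follows.

**Step 2: modulation.** Let $b(t)G_\omega$ be the projection of $\psi(t)$ on the eigenspace of $H_c$. Then $b'=i\omega b+i\kappa g(q)$. By Theorem A, $\psi(t)-q(t)G_\omega\rightharpoonup0$, so $b-q\to0$.

For $\rho\ge0$ near $r$, define real functions $Z,N,\Omega$ of $\rho$ by
$$N=(a(Z^2\rho^2)-c)Z,\qquad\Omega=\omega+\kappa N,\qquad Z=1+k(\Omega)N,$$
with values $1,0,\omega$ at $\rho=r$. The implicit function theorem applies because $1-2\mu k(\omega)=\Lambda(0)\neq0$. The solutions are smooth functions of $\rho^{2\sigma}$, where $\sigma=1$ for polynomials. In particular $\rho\,\partial_\rho N$ is bounded.

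For large $t$, evaluate these functions at $\rho=|b(t)|$ and put
$$B=Nb=g(Zb),\qquad y=q-Zb.$$
Both tend to zero. Write $o(y)$ for a function bounded by $\varepsilon(t)|y(t)|$ with $\varepsilon(t)\to0$. If $r>0$, write $b=|b|e^{i\vartheta}$ and $p=\operatorname{Re}(e^{-i\vartheta}y)$, and note that $\vartheta'\to\omega$. Linearizing $g$ gives
$$h_0:=g(q)-B=2\mu e^{i\vartheta}p+o(y),$$
where the first term is absent if $r=0$.

Where $b\ne0$ we have $b'-i\Omega b=i\kappa h_0$ and
$$|b|'=-\kappa\,(a(|q|^2)-c)\operatorname{Im}(\bar by)/|b|=o(y).$$
It follows that
$$R_1:=-iB'-\Omega B=o(y),\qquad R_2:=i\Omega'B=o(y).$$
Zeros of $b$ occur only if $r=0$. At such times $B/(\xi+\Omega)$ has derivative zero, and we put $R_1=R_2=0$.

For $\xi>0$ let $\eta=\psi-B/(\xi+\Omega)$. Then
$$\int_0^\infty\eta\,n_c\,d\xi=y,\qquad i\partial_t\eta=\xi\eta-h_0+\frac{R_1}{\xi+\Omega}+\frac{R_2}{(\xi+\Omega)^2}.$$
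Expand the last two terms in powers of $(\Omega-\omega)/(\xi+\omega)$. For $t\ge T$ with $T$ large, we obtain
$$e^{i\xi t}\eta(t)=e^{i\xi T}\eta(T)+i\sum_{j\ge0}(\xi+\omega)^{-j}\int_T^te^{i\xi s}h_j(s)\,ds,\tag{6.1}$$
where $|h_j|\le\varepsilon_T^j|y|$ for $j\ge1$. Here and below, $\varepsilon_T$ denotes quantities that tend to zero as $T\to\infty$.

**Step 3: $y\in L^2(T,\infty)$.** Extend all functions by zero to $t<T$. Integrating (6.1) against $e^{-i\xi t}n_c\,d\xi$ gives, in the sense of Laplace transforms,
$$y=y_0+\sum_{j\ge0}k_j(D)h_j,\qquad k_j(\lambda)=\int_0^\infty\frac{n_c\,d\xi}{(\xi+\lambda)(\xi+\omega)^j}.$$
The term $y_0$ comes from $\eta(T)$. It lies in $L^2$ by Plancherel, since $n_c$ is bounded. We have $k_0=k$ and $k_{j+1}(\lambda)=(k_j(\omega)-k_j(\lambda))/(\lambda-\omega)$, so the maximum principle gives $\sup|k_j|\le C^{j+1}$.

For $0<\delta\le1$, the norm $\|y\|_\delta=\|e^{-\delta t}y\|_{L^2(T,\infty)}$ is finite. In this norm $k_j(D)$ acts with symbol $k_j(\lambda-i\delta)$. Hence, uniformly in $\delta$,
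$$\|y-y_0-2\mu k(D)(e^{i\vartheta}p)\|_\delta\le\varepsilon_T\|y\|_\delta.\tag{6.2}$$

Suppose $\mu\ne0$. The operator $e^{-i\vartheta}k(D)e^{i\vartheta}-k(D+\omega)$ has norm at most $\varepsilon_T$, uniformly in $\delta$. To see this, approximate $k$ uniformly on the closed lower half-plane by polynomials in $(\lambda-i)^{-1}$. These act by causal, exponentially decaying kernels, for which the assertion follows from
$$|e^{i\vartheta(t-\tau)-i\vartheta(t)}-e^{-i\omega\tau}|\le\tau\sup_{s\ge T}|\vartheta'(s)-\omega|.$$

Multiply the expression in (6.2) by $e^{-i\vartheta}$, make this replacement, and take real parts. The operator acting on $p$ then has symbol
$$1-\mu\big(k(\omega+\lambda-i\delta)+\overline{k(\omega-\lambda-i\delta)}\big),$$
which tends uniformly to $\Lambda$ as $\delta\downarrow0$. By Step 1, $\|p\|_\delta\le C\|y_0\|_2+\varepsilon_T\|y\|_\delta$ for small $\delta$.

Inserting this in (6.2) gives $\|y\|_\delta\le C\|y_0\|_2+\varepsilon_T\|y\|_\delta$. For $\mu=0$ this bound follows directly from (6.2). Fix $T$ large and let $\delta\downarrow0$. We get $y\in L^2(T,\infty)$.

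**Step 4: conclusion.** By Plancherel and (6.1), $e^{i\xi t}\eta(t)$ converges in $L^2(n_c\,d\xi)$. Also $B\to0$. Completeness of the wave operators for $H_c$ gives $\phi\in L^2$ with
$$\psi(t)=e^{i\theta(t)}u+e^{it\Delta}\phi+o_{L^2}(1).$$
Comparison with (1.3) shows that $\nabla e^{it\Delta}(\phi-\phi_+)\to0$ in $H^{-1}$. Hence $\phi=\phi_+$, and $\|w(t)\|_2\to0$.

The remaining case is $d\in\{1,3\}$, $r=0$, $c<0$. There is then no atom, $k=1/(m-c)$ is bounded, and $g(q)=o(q)$. Steps 3 and 4 apply with $b=B=0$, $y=q$, $\mu=0$ and only the term $j=0$.

The last assertion of the theorem follows from Proposition 1, since $a$ is bounded above and $\mu\le0$. ∎

## 7. Proof of Theorem C

Costin, Costin, Lebowitz and Rokhlenko [18] found that a *linear* point interaction whose coupling is a suitable rational function of $e^{it}$ can fail to ionize. We use a coupling of this type and make it self-consistent.

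Put $m_j=m(j+1)$, and let $M$ act on power series by $M\zeta^j=m_j\zeta^j$. Let $\mathcal A$ be the Banach algebra of real power series $\sum g_j\zeta^j$ with $\sum2^j|g_j|<\infty$. Let $\mathcal U$ be the space of real series $U=\sum_{j\ge1}U_j\zeta^j$ with $\sum2^j(1+|m_j|)|U_j|<\infty$.

For $U\in\mathcal U$ and real $l,c,\varepsilon$, consider the equation in $\mathcal A$
$$(M-c)p=\varepsilon\Big(1+\frac{\zeta(\zeta-l)}{1-l\zeta}\Big)(1+U),\qquad p=(\zeta-l)(1+U).\tag{7.1}$$
It is analytic in all variables for $|l|<1/2$. It holds at $U=0$, $l=0$, $c=m_1$, $\varepsilon=0$. Its linearization there in $(U,l,c)$ is
$$(\dot U,\dot l,\dot c)\mapsto(m_1-m_0)\dot l-\dot c\,\zeta+\sum_{j\ge1}(m_{j+1}-m_1)\dot U_j\zeta^{j+1}.$$
This is an isomorphism from $\mathcal U\times\mathbb R^2$ onto $\mathcal A$. The implicit function theorem gives solutions for small $\varepsilon>0$, with
$$p=\zeta-\frac\varepsilon{m_1-m_0}+\frac{\varepsilon\zeta^2}{m_2-m_1}+O_{\mathcal A}(\varepsilon^2).$$

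Put $x=(\zeta+\zeta^{-1})/2$. On the circle $\zeta=e^{it}$, where $x=\cos t$, equation (7.1) reads $Mp=V(x)p$ with
$$V(x)=c+\frac{2\varepsilon(x-l)}{1-2lx+l^2}.$$
This function is real and has positive derivative on $[-1,1]$.

The function $p(\zeta)p(1/\zeta)$ is holomorphic for $1/2<|\zeta|<2$ and invariant under $\zeta\mapsto1/\zeta$. So it equals $S(x)$, with $S$ holomorphic in a fixed neighbourhood of $[-1,1]$. Uniformly there,
$$S(x)=1+2\varepsilon\Big(\frac1{m_2-m_1}-\frac1{m_1-m_0}\Big)x+O(\varepsilon^2).$$
The bracket is positive because $m$ is strictly concave. Hence $S'>0$ on $[-1,1]$ for small $\varepsilon$.

Define $a=V\circ S^{-1}$ on the interval $S([-1,1])$. Extend it to a bounded, strictly increasing, smooth function on $[0,\infty)$. Set
$$\psi(t)=\sum_{j\ge0}p_je^{i(j+1)t}G_{j+1}.$$
The series converges in $C^1(\mathbb R;X)$, because $p_j=O(2^{-j})$ and $\|G_{j+1}\|_X$ grows at most polynomially. Its charge is $q(t)=e^{it}p(e^{it})$. So $|q(t)|^2=S(\cos t)$ is nonconstant, and
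$$\sum_jm_jp_je^{i(j+1)t}=V(\cos t)\,q(t)=F(q(t)).$$
By (1.1), $\psi$ is a $2\pi$-periodic solution of (1.2).

If the conclusion of Theorem A(i) held, weak limits along $t_n=2\pi n$ would give $\psi(0)\in\mathcal S$. By uniqueness $|q|$ would then be constant, a contradiction. ∎
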